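\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fS{\mathfrak{S}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cInn}{\overline{\operatorname{Inn}}}
\newcommand\inpr[2]{\langle #1,#2\rangle}

\title[Representations of automorphism groups of factors]{Unitary representations of the automorphism groups of injective factors}
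\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the continuous unitary representations of the automorphism groups of the injective factors of type II and of type III$_\lambda$, $0<\lambda\leq 1$. In particular, the automorphism group of the hyperfinite II$_1$ factor is of type I and has Kazhdan's property (T).
\end{abstract}

\maketitle

\section{Introduction}

A Polish group that is not locally compact has no Haar measure, and there is no general reason why its unitary representations should admit a classification. Nevertheless, the symmetry groups of several basic objects of analysis have a representation theory almost as simple as that of a compact group.

\begin{definition}
By a \textit{representation} of a topological group $G$ we mean a strongly continuous unitary representation. We say that $G$ is \textit{of type I} if each of its representations generates a type I von Neumann algebra.
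\end{definition}

Lieberman \cite{L} classified the representations of the group of all permutations of a countable set, and Kirillov \cite{K} and Olshanski \cite{O} those of the unitary group $U(\ell^2)$. In both cases every representation is a direct sum of irreducible ones that occur in tensor powers. Neretin \cite{N92} obtained the corresponding list for the automorphism group of a Lebesgue probability space, and Tsankov \cite{Ts} treated all oligomorphic groups. Bekka \cite{B} deduced property (T) for $U(\ell^2)$ from the classification, and Ibarluc\'ia \cite{I} later proved property (T) for all Roelcke precompact Polish groups.

The noncommutative counterpart of the Lebesgue space is the hyperfinite II$_1$ factor $\cR$. For the unitary groups of operator algebras, there are versions of Schur--Weyl duality due to Belti\c{t}\u{a}--Neeb \cite{BN}, Enomoto--Izumi \cite{EI} and Nessonov \cite{Ne}, and the indecomposable characters of $U(\cR)$ were determined in \cite{EI}. For the group $\Aut(\cR)$, the closest earlier result is that of Nessonov--Sinel'shchikov \cite{NS}. They proved that its commutant on $(L^2(\cR)\ominus\C1)^{\otimes p}$ is generated by the symmetric group $\fS_p$, which gives an irreducible representation for each Young diagram. Their work leaves open whether there are any others. To our knowledge, it has also been unknown whether $\Aut(\cR)$ is of type I and whether it has property (T). The theorem of \cite{I} does not apply, since $\cR$ is not separably categorical \cite{FHS}, and so $\Aut(\cR)$ is not Roelcke precompact (see \cite{BT}). The purpose of this paper is to answer these questions, for $\cR$ and for all the other injective factors not of type III$_0$.

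All factors below have separable predual, and we refer to \cite{T} for their general theory. Let $M$ act standardly on $L^2(M)$ with modular conjugation $J$, and let $U_\alpha$ be the canonical implementation of $\alpha\in\Aut(M)$. We give $\Aut(M)$ its usual Polish topology, which is the strong operator topology of the unitaries $U_\alpha$ \cite{H75}. The closure of the inner automorphisms is denoted by $\cInn(M)$. For a Young diagram $\mu$ with $|\mu|$ boxes, $S_\mu$ denotes the Schur functor. Thus $S_\mu(X)$ is the restriction of $X^{\otimes|\mu|}$ to the range of a fixed minimal projection of type $\mu$ in $\C[\fS_{|\mu|}]$, and the empty diagram gives the trivial representation.

\begin{theorem}\label{main1}
Let $\pi_0$ be the natural representation of $\Aut(\cR)$ on $L^2(\cR)\ominus\C1$. Then every representation of $\Aut(\cR)$ is a direct sum of copies of the mutually inequivalent irreducible representations $S_\mu(\pi_0)$, where $\mu$ runs over all Young diagrams.
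\end{theorem}

In type III a continuous parameter appears. Put $\cH=L^2(M)\ominus\C1$ if $M$ is of type II$_1$, and $\cH=L^2(M)$ otherwise. For $M$ of type II, put $\pi_0(\alpha)=U_\alpha|_\cH$. For $M$ of type III, fix a faithful normal state $\varphi$, and use the Connes cocycle to define
\begin{equation}\label{pit}
\pi_t(\alpha)=[D\varphi:D(\varphi\circ\alpha^{-1})]_{-t}\,U_\alpha,\qquad t\in\R.
\end{equation}
By the chain rule and the continuity of the cocycle, $\pi_t$ is a representation of $\Aut(M)$ whose equivalence class does not depend on $\varphi$. It is the action on densities of weight $1/2+it$, whose commutative version is familiar for nonsingular transformations (see \cite{N13}). We have $\pi_t(\Ad u)=\sigma^\varphi_{-t}(u)JuJ$. We set
$$\Theta=\begin{cases}
\{0\},& M \text{ of type II},\\
[0,2\pi/|\log\lambda|),& M \text{ of type III}_\lambda,\ 0<\lambda<1,\\
\R,& M \text{ of type III}_1.
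\end{cases}$$
Let $\cY$ be the set of maps $\Lambda$ from $\Theta$ to Young diagrams such that $\Lambda(t)$ is empty for all but finitely many $t$. For $\Lambda\in\cY$, put $|\Lambda|=\sum_t|\Lambda(t)|$ and
$$\pi_\Lambda=\bigotimes_{t\in\Theta}S_{\Lambda(t)}(\pi_t),$$
and let $\cH_\Lambda$ be the space of $\pi_\Lambda$. Listing the support of $\Lambda$ as $t_1<\dots<t_r$, we write $\cY$ as a countable disjoint union of Borel subsets of the spaces $\R^r$, on each of which $\cH_\Lambda$ is constant. This makes $\cY$ a standard Borel space.

For injective $M$, the group $\cInn(M)$ is the kernel of the Connes--Takesaki module \cite{C75}, \cite{KST}. The quotient $\Aut(M)/\cInn(M)$ is trivial in types II$_1$ and III$_1$, is $\R$ in type II$_\infty$, and is $\T$ in type III$_\lambda$ with $0<\lambda<1$.

\begin{theorem}\label{main2}
Let $M$ be an injective factor of type II or of type III$_\lambda$ with $0<\lambda\leq1$. Let $G$ be either $\Aut(M)$ or $\cInn(M)$, and let $\widehat Q$ be the dual of the abelian group $Q=G/\cInn(M)$.
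\begin{itemize}
\item[(1)] The representations $\chi\pi_\Lambda$ with $(\chi,\Lambda)\in\widehat Q\times\cY$ are irreducible and mutually inequivalent, and every irreducible representation of $G$ is equivalent to one of them.
\item[(2)] Every representation of $G$ on a separable Hilbert space is equivalent to
$$\int^\oplus_{\widehat Q\times\cY}m(\chi,\Lambda)\,\chi\pi_\Lambda\,d\nu(\chi,\Lambda)$$
for a finite Borel measure $\nu$ and a Borel multiplicity function $m$ with values in $\{1,2,\ldots,\infty\}$. The measure class of $\nu$ is unique, and $m$ is unique almost everywhere.
\item[(3)] $G$ is of type I.
\end{itemize}
\end{theorem}

For instance, an irreducible representation of the automorphism group of the injective III$_1$ factor is the same thing as a finite set of real numbers, each labelled with a non-empty Young diagram. The exclusion of type III$_0$ is necessary.

\begin{theorem}\label{main3}
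For an injective factor $M$, the group $\cInn(M)$ is of type I if and only if $M$ is not of type III$_0$.
\end{theorem}

The classification also settles the question of property (T).

\begin{cor}\label{Kazhdan}
For $M$ as in Theorem \ref{main2}, the group $\cInn(M)$ has a Kazhdan set with two elements and Kazhdan constant at least $\sqrt{2-\sqrt3}$. In particular, the automorphism groups of the injective factors of types II$_1$ and III$_1$ have property (T).
\end{cor}

This property of $\Aut(\cR)$ is not inherited from its dense subgroup of inner automorphisms, because $U(\cR)$ has no finite Kazhdan set by a theorem of Pestov \cite{P}.

We prove Theorem \ref{main2} by restricting a positive definite function to the unitary groups of matrix subalgebras. The first step is a bound, independent of the matrix size, on the degrees of the representations that carry most of the function. For characters, such bounds are the basis of the work of Okounkov--Olshanski \cite{OO} and of Enomoto--Izumi \cite{EI}, who obtain them from fourth moments. We need one for functions that are not central, and we get it from the heat kernel. Next, as in Olshanski's treatment of $U(\ell^2)$, we pass to vectors fixed by a small subgroup. Invariant theory and St{\o}rmer's de Finetti theorem then express the function through infinite tensor products of bimodules. Finally, continuity leaves only the modular bimodules. This last step is a relative of the description of centrally trivial automorphisms in \cite{C75}, \cite{KST}.

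\section{Preliminaries}

In Sections 2--6, $M$ is as in Theorem \ref{main2}, and $G_0=\cInn(M)$. Inner products are linear in the first variable.

\subsection{Infinite tensor products}
By the uniqueness theorems of Connes \cite{C76} and Haagerup \cite{H87}, and the computation of types in \cite{AW}, we may assume
$$M=\bigotimes_{j=1}^\infty(M_k(\C),\Tr(h\,\cdot)),\qquad h=\diag(h_1,\ldots,h_k)=\tfrac12 1_2\otimes h'.$$
Here $h'$ is the density matrix proportional to $1$, $\diag(1,0)$, $\diag(1,\lambda)$, or $\diag(1,\lambda_1,\lambda_2)$, in types II$_1$, II$_\infty$, III$_\lambda$, and III$_1$ respectively, with $\log\lambda_1/\log\lambda_2$ irrational. In type III we take the product state as $\varphi$, so that $\sigma^\varphi_t=\bigotimes\Ad h^{it}$.

We call the index $j$ a \textit{site}. Let $A_n$ be the tensor product over the first $n$ sites, $A=\bigcup_nA_n$, and $\Gamma=\bigcup_nU(A_n)$. By the Kaplansky density theorem, $\Ad\Gamma$ is dense in $G_0$. Let $D_j$ be the copy of $M_2(\C)\otimes1$ at the site $j$. Let $C_n\subset A$ be the $*$-algebra of the elements $1_{A_n}\otimes x$, where $x\in M_k(\C)^{\otimes m}$ commutes with $h^{\otimes m}$ and $m$ is arbitrary. It contains $D_j$ for $j>n$, the diagonal matrices at these sites, and the unitary flipping any two of these sites.

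Let $W$ be $M_k(\C)$ with the Hilbert--Schmidt inner product, and let $\mathcal B=\bigotimes_{j}B(W)$ be the corresponding UHF algebra. For $x\in A_n$, left and right multiplication by $x$ on $W^{\otimes n}$ are elements $l(x)$ and $r(x)$ of $\mathcal B$. These elements generate $\mathcal B$. We put $\kappa(u)=l(u)r(u^*)$ for $u\in\Gamma$.

Let $\Psi\subset W$ be the set of diagonal unit vectors. For $\psi\in\Psi$, the algebra $\mathcal B$ acts irreducibly on $H_\psi=\bigotimes_j(W,\psi)$. We regard $W^{\otimes n}$ as the subspace $W^{\otimes n}\otimes\psi\otimes\psi\otimes\cdots$ of $H_\psi$, and write $\kappa_\psi(u)\xi=u\xi u^*$ for the action of $\kappa(u)$ on $H_\psi$. If $\psi$ is a scalar matrix, let $H^0_\psi$ be the orthogonal complement of the invariant vector $\psi^{\otimes\infty}$. Otherwise let $H^0_\psi=H_\psi$.

The space $H_{h^{1/2}}$ is the standard form of $M$, and $\kappa_{h^{1/2}}(u)=U_{\Ad u}$. (In type II$_\infty$, it is the tensor product of $L^2(\cR)$ and the Hilbert--Schmidt operators on $\ell^2$.) In type III, left multiplication by $h^{-it}$ at every site is a unitary from $H_{h^{1/2+it}}$ onto $H_{h^{1/2}}$ carrying $\kappa(u)$ to $\sigma^\varphi_{-t}(u)JuJ$. Hence in all cases
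\begin{equation}\label{identification}
\kappa_{h^{1/2+it}}|_{H^0_{h^{1/2+it}}}\cong\pi_t\circ\Ad,\qquad t\in\Theta.
\end{equation}

The compression used in the next lemma appears in a similar role in \cite[Theorem 4.1]{EI}.

\begin{lemma}\label{compression}
Let $(F_m)$ be an increasing sequence of full matrix algebras with a common unit, and let $l,r$ be commuting unital left and right $*$-actions of $F=\bigcup_mF_m$ on a Hilbert space. Then $e_m=\int_{U(F_m)}l(u)r(u^*)\,du$ decreases to the projection $e$ onto the $F$-central vectors. The von Neumann algebra generated by the operators $l(u)r(u^*)$, $u\in\bigcup_mU(F_m)$, contains $(1-e)l(x)r(y)(1-e)$ for all $x,y\in F$.
\end{lemma}

\begin{proof}
The operator $e_m$ is the projection onto the $F_m$-central vectors, which gives the first statement. The conjugation action of $U(F_m)$ on the traceless part of $F_m$ is irreducible and non-trivial. Thus the span of the operators $l(u)r(u^*)$, $u\in U(F_m)$, contains $(1-e_m)l(x)r(y)(1-e_m)$ for $x,y\in F_m$. Let $m\to\infty$.
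\end{proof}

\begin{lemma}\label{irreducible}
For $\psi\in\Psi$, the projections $e_m$ associated with $F_m=A_m$ converge strongly to $0$ on $H^0_\psi$, and $\kappa_\psi$ is irreducible on $H^0_\psi$. The tensor product of $\kappa_\psi|_{H^0_\psi}$ with any unitary representation of $\Gamma$ has no non-zero invariant vector.
\end{lemma}

\begin{proof}
For $\xi\in W^{\otimes n}$ and $m\geq n$, we have $\|e_m\xi\|=|\inpr{\psi}{k^{-1/2}1}|^{m-n}\|e_n\xi\|$. This shows that $1-e$ is the projection onto $H_\psi^0$, and irreducibility follows from Lemma \ref{compression}. An invariant vector in a tensor product gives a compact operator in the commutant of this infinite dimensional irreducible representation, and so it is zero.
\end{proof}

\subsection{Positive definite functions}
We say that a sequence $(u_j)$ in $\Gamma$ is \textit{null} if $\Ad u_j\to\mathrm{id}$ in $\Aut(M)$, that is, if $\kappa_{h^{1/2}}(u_j)\to1$ weakly. A sequence converging strongly to $1$ in $M$ is null, and so is a sequence of scalars. A positive definite function $f$ on $\Gamma$ is \textit{admissible} if $f(u_j)\to f(1)$ for every null sequence. The diagonal matrix coefficients of representations of $G_0$ give admissible functions. If an admissible function is a sum of positive definite functions $g$, then each $g$ is admissible, because $\Re(g(1)-g(u))\geq0$ for every summand.

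\begin{lemma}\label{tame}
Every representation $\rho$ of $G_0$ is a direct sum of cyclic representations, each with a cyclic vector fixed by $\Ad U(C_n)$ for some $n$.
\end{lemma}

\begin{proof}
For $u\in U(C_n)$, the operator $\kappa_{h^{1/2}}(u)$ fixes $W^{\otimes n}$ pointwise. Hence every sequence $u_n\in U(C_n)$ is null. Given a unit vector $\xi$, it follows that for large $n$ the orbit of $\xi$ under $\Ad U(C_n)$ lies within distance $1/2$ of $\xi$. The vector of least norm in the closed convex hull of this orbit is non-zero and fixed. This applies to each subrepresentation, and we conclude by Zorn's lemma.
\end{proof}

\section{Estimates for the unitary group $U(d)$}

In this section $\kappa(u)$ denotes conjugation by $u\in U(d)$ on the Hilbert space $M_d(\C)$.

\subsection{Degree estimate}

\begin{lemma}\label{degree}
Let $f$ be a continuous positive definite function on $U(d)$ that equals $1$ on the scalars. There are positive functionals $\omega_p$ on $B(M_d(\C)^{\otimes p})$, $p\geq0$, with $f(u)=\sum_p\omega_p(\kappa(u)^{\otimes p})$ and the following property. If a state $\phi$ on $M_d(\C)$ and constants $\varepsilon,C>0$ satisfy
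$$1-\Re f(u)\leq\varepsilon+C(1-\Re\phi(u)),\qquad u\in U(d),$$
then $\sum_{p\geq C/\varepsilon}\|\omega_p\|\leq4\varepsilon$.
\end{lemma}

\begin{proof}
Write $f(u)=\sum_w\Tr(T_w\varrho_w(u))$ with $T_w\geq0$, where $\varrho_w$ is the irreducible representation with highest weight $w=(w_1\geq\dots\geq w_d)$. Only weights with $\sum_iw_i=0$ occur. For such a weight, $\varrho_w$ is contained in $\kappa^{\otimes p}$ with $p=p(w)=\frac12\sum_i|w_i|$. Collecting the terms with $p(w)=p$ defines $\omega_p$, and $\|\omega_p\|=\sum_{p(w)=p}\Tr T_w$.

The Casimir eigenvalue of $\varrho_w$ is $c(w)=\sum_iw_i^2+\sum_{i<j}(w_i-w_j)$. When $\sum_iw_i=0$, we have
$$c(w)\geq\frac12\sum_{i,j}|w_i-w_j|\geq\frac12\sum_i\Big|\sum_j(w_i-w_j)\Big|=d\,p(w).$$
For $s>0$, the heat kernel gives a probability measure $\eta$ on $U(d)$ with $\int\varrho_w\,d\eta=e^{-sc(w)/d}1$ for all $w$. Since $c(1,0,\ldots,0)=d$, we have $\int u\,d\eta(u)=e^{-s}1$. Integrating the assumed inequality, we obtain
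$$\sum_p(1-e^{-sp})\|\omega_p\|\leq\varepsilon+Cs.$$
Take $s=\varepsilon/C$ and use $1-e^{-1}\geq1/2$.
\end{proof}

\subsection{Invariant vectors}
Identify $M_d(\C)^{\otimes p}$ with the operators on $(\C^d)^{\otimes p}$. For $\tau\in\fS_p$, let $E_\tau$ be the projection onto the vectors on which left multiplication by $x$ in the $i$-th factor agrees with right multiplication by $x$ in the $\tau(i)$-th factor, for all $i$ and $x$. The ranges of the $E_\tau$ are the lines through the $p!$ permutation operators. Let $E$ be the projection onto the vectors fixed by $\kappa^{\otimes p}$.

\begin{lemma}\label{invariants}
We have $\|E_\tau E_{\tau'}\|\leq1/d$ for $\tau\neq\tau'$, and $\|E-\sum_\tau E_\tau\|\leq p!/d$.
\end{lemma}

\begin{proof}
A permutation with $c$ cycles has trace $d^c$ on $(\C^d)^{\otimes p}$, which gives the first inequality. By Schur--Weyl duality, $\sum_\tau E_\tau$ has the same range as $E$. Its non-zero eigenvalues are eigenvalues of the Gram matrix of the normalized permutation operators, and this matrix is within $p!/d$ of the identity.
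\end{proof}

\section{Schur--Weyl duality for injective factors}

For $M=\cR$, the theorem of this section recovers the duality of \cite{NS} by a different argument. We begin with degree one.

\begin{lemma}\label{degree one}
Let $\eta$ be a finite Borel measure on $\Theta$. The operators $\int^\oplus\pi_t(\Ad u)\,d\eta(t)$, $u\in\Gamma$, generate $L^\infty(\Theta,\eta)\overline\otimes B(\cH)$.
\end{lemma}

\begin{proof}
In type II this is Lemma \ref{irreducible}. In type III, let $x\in A$ act on the left by the field $t\mapsto\sigma^\varphi_{-t}(x)$, and on the right by the constant field. By Lemmas \ref{compression} and \ref{irreducible}, the generated algebra contains both actions. Let $x_j$ be the matrix unit $e_{ab}$ at the site $j$. As $j\to\infty$, the operator $\xi\mapsto\sigma^\varphi_{-t}(x_j)\xi x_j^*$ converges weakly to the scalar $(h_ah_b)^{1/2}(h_a/h_b)^{-it}$. These functions of $t$ separate the points of $\Theta$, so the algebra contains $L^\infty(\Theta,\eta)$. The matrix units of $A_n$ are eigenvectors of $\sigma^\varphi$, so it also contains the constant fields with values in $M$ and in $M'$.
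\end{proof}

\begin{theorem}\label{SW}
Let $\nu$ be a finite Borel measure on $\cY$. The von Neumann algebra $\cN$ generated by $\int^\oplus\pi_\Lambda(\Ad u)\,d\nu(\Lambda)$, $u\in\Gamma$, is the algebra $\int^\oplus B(\cH_\Lambda)\,d\nu(\Lambda)$ of all decomposable operators.
\end{theorem}

\begin{proof}
For a Borel field $X=(X_t)_{t\in\Theta}$ of contractions on $\cH$, put
$$\widehat X=\int^\oplus\bigotimes_tS_{\Lambda(t)}(X_t)\,d\nu(\Lambda).$$
If such fields satisfy $X^{(j)}_t\to X_t$ weakly for each $t$, then $\widehat{X^{(j)}}\to\widehat X$ weakly.

We first show that $\widehat X\in\cN$ when $X_t=\sum_{i=1}^rc_i\pi_t(\Ad u_i)$ is a convex combination. We may assume that the $c_i$ are dyadic rationals. Choose a partition of unity $q_{1,j},\ldots,q_{r,j}$ by projections in $D_{j+1}\otimes\dots\otimes D_{j+b}$ with normalized traces $c_1,\ldots,c_r$, where $b$ is fixed. For large $j$, the element $v_j=\sum_iu_iq_{i,j}$ is unitary. The $q_{i,j}$ commute with the tensor powers of $h$. Hence for $\xi,\xi'\in W^{\otimes n}\cap\cH$ and large $j$,
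$$\inpr{\pi_t(\Ad v_j)\xi}{\xi'}=\sum_ic_i\inpr{\pi_t(\Ad u_i)\xi}{\xi'}.$$
Thus $\pi_t(\Ad v_j)\to X_t$ weakly, and $\widehat X\in\cN$.

By Carath\'eodory's theorem, the projection $e_m\in B(W^{\otimes m})$ is a convex combination of finitely many $\kappa(u)$. In view of (\ref{identification}), we can apply the preceding paragraph to $(1+e_m)/2$. Letting $m\to\infty$, we see from Lemma \ref{irreducible} that $\cN$ contains multiplication by $2^{-|\Lambda|}$. We may therefore assume that $|\Lambda|=p$ almost everywhere, for a fixed $p\geq1$.

Now $\widehat X$ makes sense for all bounded fields, and it is a homogeneous polynomial of degree $p$ in $X$. For $X_t=\sum_ic_i\pi_t(\Ad u_i)$, it belongs to $\cN$ when all $c_i\geq0$, and hence for all complex $c_i$. These fields form a unital $*$-algebra. For a Borel set $I\subset\Theta$, put
$$m_\Lambda(I)=\sum_{t\in I}|\Lambda(t)|,\qquad\eta(I)=\int m_\Lambda(I)\,d\nu(\Lambda).$$
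By Lemma \ref{degree one} and the Kaplansky density theorem, every bounded Borel field is the strong limit, $\eta$-almost everywhere, of an essentially bounded sequence from this $*$-algebra. An $\eta$-null set misses the support of $\nu$-almost every $\Lambda$. Therefore $\widehat X\in\cN$ for every bounded Borel field $X$.

Taking $X_t=2$ on $I$ and $X_t=1$ elsewhere, we see that $\cN$ contains multiplication by every bounded Borel function of the measure $m_\Lambda$. Fix disjoint intervals $I_1,\ldots,I_r$ with rational endpoints, and positive integers $n_1,\ldots,n_r$ with sum $p$. Let $Z$ be the set of $\Lambda$ whose support consists of one point $t_j$ in each $I_j$, with $|\Lambda(t_j)|=n_j$. Then $\cN$ contains $1_Z$ and the bounded Borel functions of $(t_1,\ldots,t_r)$ on $Z$. Split $Z$ into the sets $Z_{\mu_1,\ldots,\mu_r}$ according to the diagrams $\mu_j=\Lambda(t_j)$.

The fields that are constant and unitary on each $I_j$, and equal to $1$ elsewhere, give a representation of $U(\cH)^r$ in $\cN$. Over $Z_{\mu_1,\ldots,\mu_r}$ it is a multiple of $S_{\mu_1}\otimes\dots\otimes S_{\mu_r}$. By Schur--Weyl duality for $U(\cH)$ \cite{Se}, these are mutually inequivalent irreducible representations. Hence $\cN$ contains all the constant fields over $Z_{\mu_1,\ldots,\mu_r}$, and so all the decomposable operators over this set. Countably many such sets cover $\{|\Lambda|=p\}$.
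\end{proof}

\section{Admissible positive definite functions}

Throughout this section, $f$ is an admissible positive definite function on $\Gamma$ that equals $1$ on $U(C_n)$, for a fixed $n\geq1$. We write $l_i$, $r_i$, $\kappa_i$ for $l$, $r$, $\kappa$ in the $i$-th factor of $\mathcal B^{\otimes p}$.

\begin{lemma}\label{polynomial}
There are positive functionals $\omega_p$ on $\mathcal B^{\otimes p}$ with $\sum_p\|\omega_p\|=1$ and $f(u)=\sum_{p\geq0}\omega_p(\kappa(u)^{\otimes p})$ for all $u\in\Gamma$.
\end{lemma}

\begin{proof}
Fix a faithful normal state $\phi$ on $M$. If $\Re\phi(u_j)\to1$, then $u_j\to1$ strongly, and $f(u_j)\to1$. Hence for each $\varepsilon>0$ there is $C>0$ with $1-\Re f\leq\varepsilon+C(1-\Re\phi)$ on all of $\Gamma$. Apply Lemma \ref{degree} to $U(A_m)$, and extend the resulting functionals to positive functionals $\omega_{m,p}$ on $\mathcal B^{\otimes p}$. Then $\sum_p\|\omega_{m,p}\|=1$, and the tails of this series are small uniformly in $m$. Pass to a subsequence along which $\omega_{m,p}$ converges weak$*$ for every $p$.
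\end{proof}

Since $f=1$ on $U(C_n)$, the GNS vector of each $\omega_p$ is fixed by $\kappa(u)^{\otimes p}$ for $u\in U(C_n)$. We next make it invariant in each of the $p$ factors separately.

\begin{lemma}\label{pairing}
Let $\Omega$ be a vector in a representation of $\mathcal B^{\otimes p}$ that is fixed by $\kappa(u)^{\otimes p}$ for $u\in U(C_n)$. Then the function $\inpr{\kappa(u)^{\otimes p}\Omega}{\Omega}$ on $\Gamma$ is a finite sum of functions $\omega(\kappa(u)^{\otimes p})$, where $\omega$ is a positive functional on $\mathcal B^{\otimes p}$ with
\begin{equation}\label{separate}
\omega(\kappa_i(u))=\omega(1),\qquad u\in U(C_n),\quad 1\leq i\leq p.
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\in\fS_p$ and $n\leq a<b$, let $E^{a,b}_\tau$ be the projection onto the vectors $\xi$ such that $l_i(x)\xi=r_{\tau(i)}(x)\xi$ for all $i$ and all $x\in D_{a+1}\otimes\dots\otimes D_b$. It decreases in $b$ to a projection $E^a_\tau$, which increases in $a$ to a projection $Z_\tau$. Lemma \ref{invariants} with $d=2^{b-a}$ shows that the $E^a_\tau$ are mutually orthogonal for fixed $a$, and that $\Omega=\sum_\tau E^n_\tau\Omega$. Hence the $Z_\tau$ are mutually orthogonal, and $\Omega_\tau=Z_\tau\Omega$ equals $E^n_\tau\Omega$. Since $E^a_\tau$ commutes with $l_i(A_a)$ and $r_i(A_a)$, the projection $Z_\tau$ commutes with $\mathcal B^{\otimes p}$. Therefore
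$$\inpr{\kappa(u)^{\otimes p}\Omega}{\Omega}=\sum_\tau\inpr{\kappa(u)^{\otimes p}\Omega_\tau}{\Omega_\tau},$$
and each $\Omega_\tau$ is fixed by $\kappa(u)^{\otimes p}$ for $u\in U(C_n)$.

Permuting the $r_i$ defines an automorphism of $\mathcal B^{\otimes p}$ that fixes every $\kappa(u)^{\otimes p}$. It thus suffices to prove (\ref{separate}) for the vector functional of $\Omega_\tau$ with $\tau$ the identity. Differentiating the invariance gives $\sum_i(l_i(y)-r_i(y))\Omega_\tau=0$ for $y\in C_n$. Let $x\in C_n$, and put $\xi_i=(l_i(x)-r_i(x))\Omega_\tau$. Choose a site $j>n$ beyond those of $x$, and anticommuting self-adjoint unitaries $z,v\in D_j$. Taking $y=xz$ and using $r_i(z)\Omega_\tau=l_i(z)\Omega_\tau$, we get
$$\sum_il_i(z)\xi_i=0.$$
Each $\kappa_i(v)$ fixes all the vectors $\xi_{i'}$. So it changes the sign of the $i$-th term of this sum and fixes the other terms. Hence $\xi_i=0$ for every $i$, which implies (\ref{separate}).
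\end{proof}

Consider now functions of the form
\begin{equation}\label{tensor}
g(u)=\int_Y\inpr{(\kappa_{\psi_1(y)}(u)\otimes\dots\otimes\kappa_{\psi_p(y)}(u))\zeta(y)}{\zeta(y)}\,d\nu(y).
\end{equation}
Here $\nu$ is a finite measure on a standard Borel space $Y$, the maps $\psi_i:Y\to\Psi$ and $\zeta:Y\to(W^{\otimes n})^{\otimes p}$ are Borel, and $\|\zeta(y)\|=1$. The case $p=0$ gives a constant. We call (\ref{tensor}) \textit{reduced} if $\zeta(y)\in\bigotimes_iH^0_{\psi_i(y)}$ for all $y$.

\begin{lemma}\label{deFinetti}
The function $f$ is a countable sum of reduced functions of the form $(\ref{tensor})$, all of which are admissible.
\end{lemma}

\begin{proof}
Let $\omega$ satisfy (\ref{separate}). Write $\mathcal B^{\otimes p}=F\otimes\bigotimes_{j>n}B(W^{\otimes p})$, where $F=B((W^{\otimes n})^{\otimes p})$. If $v\in C_n$ flips two sites, then $\kappa_i(v)$ flips the two corresponding copies of $W$ in the $i$-th factor. In particular, $\omega$ is invariant under the finite permutations of the sites $j>n$.

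St{\o}rmer's theorem \cite{St} says that a permutation invariant positive functional on an infinite tensor power equals $\int s^{\otimes\infty}\,d\nu(s)$ for a unique finite measure $\nu$ on the state space. Apply it to $\omega(b\otimes\cdot)$ for $b\in F_+$. The resulting measure $\nu_b$ is additive and positively homogeneous in $b$, and $\nu_b\leq\|b\|\nu_1$. Taking Radon--Nikodym derivatives, we obtain
$$\omega=\int\omega^s\otimes s^{\otimes\infty}\,d\nu_1(s),$$
where $s$ runs over the states of $B(W^{\otimes p})$, and $\omega^s$ is a Borel family of states of $F$.

Let $s_i$ be the density matrix of the $i$-th marginal of $s$. For a flip, (\ref{separate}) reads $\int\Tr(s_i^2)\,d\nu_1=\int1\,d\nu_1$. Hence almost surely every marginal is pure (cf.\ \cite{HM}), and $s$ is the vector state of some $\psi_1\otimes\dots\otimes\psi_p$, which can be chosen to be Borel in $s$. For a diagonal unitary $u$ at the site $n+1$, (\ref{separate}) gives $u\psi_iu^*=\psi_i$ almost surely. Thus $\psi_i\in\Psi$. If $T_s$ is the density of $\omega^s$, then $\omega^s$ is the sum of the vector functionals of the columns of $T_s^{1/2}$. Absorbing the norms of these columns into the measure, we write $\omega(\kappa(u)^{\otimes p})$ as a finite sum of functions (\ref{tensor}).

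Finally, split $Y$ according to which of the $\psi_i(y)$ are scalar. In each scalar factor, decompose $\zeta(y)$ along $H_\psi=\C\psi^{\otimes\infty}\oplus H^0_\psi$, and delete the factors on which $\Gamma$ acts trivially. This gives a finite sum of reduced functions. Now apply Lemmas \ref{polynomial} and \ref{pairing}. The summands are admissible because $f$ is.
\end{proof}

It remains to determine the $\psi_i$. We find first their absolute values and then their phases.

\begin{lemma}\label{modulus}
If a reduced function $(\ref{tensor})$ is admissible, then $|\psi_i(y)|=h^{1/2}$ for all $i$ and almost all $y$.
\end{lemma}

\begin{proof}
The minimal diagonal projections over $m$ sites are indexed by the words of length $m$ in the letters $1,\ldots,k$. Over the sites $m+1,\ldots,2m$, let $q_m$ be the sum of those for which the frequency of some letter $s$ differs from $h_s$ by more than $m^{-1/3}$. Let $\psi\in\Psi$ and $\xi\in W^{\otimes a}\subset H_\psi$. For $m\geq a$ we have $q_m\xi=\xi q_m$. By Chebyshev's inequality for the probability vector $|\psi|^2$, the vector $q_m\xi$ tends to $0$ if $|\psi|^2=h$, and to $\xi$ otherwise.

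Fix $u\in\Gamma$, and put $u_m=uq_m+1-q_m$, which is unitary for large $m$. Then
$$\kappa_\psi(u_m)\xi=q_m\kappa_\psi(u)\xi+(1-q_m)\xi.$$
So $\kappa_\psi(u_m)$ converges strongly to $1$ if $|\psi|^2=h$, and to $\kappa_\psi(u)$ otherwise. In particular, $(u_m)$ is null and $g(u_m)\to g(1)$. Let $I(y)=\{i;\ |\psi_i(y)|^2\neq h\}$. By dominated convergence, $\zeta(y)$ is almost surely fixed by $\bigotimes_{i\in I(y)}\kappa_{\psi_i(y)}(u)\otimes1$. Letting $u$ run over a countable norm dense subset of $\Gamma$, we see from Lemma \ref{irreducible} that $I(y)$ is almost surely empty.
\end{proof}

Let $S=\{s;\ h_s>0\}$ and $L=\{a\in\Z^S;\ \sum_sa_s=0\}$. For $a\in L$ and $z\in\T^S$, put $\ell(a)=\sum_sa_s\log h_s$ and $z^a=\prod_sz_s^{a_s}$. The closure of $\ell(L)$ is $\{0\}$, $(\log\lambda)\Z$, or $\R$, according to the type of $M$. In each case the characters of this closure are the functions $x\mapsto e^{itx}$, parametrized bijectively by $t\in\Theta$. For $\psi=zh^{1/2}$, put
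$$c_z(u)=\inpr{\kappa_\psi(u)\psi^{\otimes\infty}}{\psi^{\otimes\infty}}.$$

\begin{lemma}\label{shift}
Let $a^{(j)}\in L$ satisfy $\ell(a^{(j)})\to0$. Then there are $u_j\in\Gamma$, supported on the sites beyond $j$, with $\sup_z|c_z(u_j)-z^{-a^{(j)}}|\to0$.
\end{lemma}

\begin{proof}
Fix $a\in L$ and a block of $m$ sites beyond $j$. Give $S^m$ the product measure $P$ of $(h_s)$, and let $Y_N\subset S^m$ be the set of words in which each letter $s$ occurs $N_s$ times. For each $N$, map a subset of $Y_N$ of size $\min\{|Y_N|,|Y_{N+a}|\}$ injectively into $Y_{N+a}$. Let $\Delta$ be the union of these subsets. Extend the resulting injection to a permutation of all the words, and let $u$ be its permutation matrix. If $m\to\infty$ and $N_s/m\to h_s$, then
$$\frac{|Y_{N+a}|}{|Y_N|}=\prod_s\frac{N_s!}{(N_s+a_s)!}\longrightarrow e^{-\ell(a)}.$$
By the law of large numbers, $P(\Delta)\to\min\{1,e^{-\ell(a)}\}$.

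Write $\psi(\mathbf s)$ for the diagonal entry of $\psi^{\otimes m}$ at the word $\mathbf s$. Then $c_z(u)=\sum_{\mathbf s}\psi(\mathbf s)\overline{\psi(u\mathbf s)}$, and $\psi(u\mathbf s)=z^ae^{\ell(a)/2}\psi(\mathbf s)$ for $\mathbf s\in\Delta$. The Cauchy--Schwarz inequality on the complement of $\Delta$ gives
$$|c_z(u)-z^{-a}e^{\ell(a)/2}P(\Delta)|\leq(1-P(\Delta))^{1/2}.$$
Take $a=a^{(j)}$, with $m$ large enough depending on $j$.
\end{proof}

\begin{lemma}\label{phase}
If a reduced function $(\ref{tensor})$ is admissible, then there are Borel maps $t_i:Y\to\Theta$ such that $\psi_i(y)\in\T\,h^{1/2+it_i(y)}$ almost everywhere.
\end{lemma}

\begin{proof}
By Lemma \ref{modulus}, we can write $\psi_i(y)=z_i(y)h^{1/2}$ with $z_i(y)\in\T^S$. Let $a^{(j)}$ and $u_j$ be as in Lemma \ref{shift}. Let $q_j$ be the projection $e_{11}\otimes1$ at a site beyond $j$ and beyond those of $u_j$, and put $v_j=u_jq_j+1-q_j$. Then $c_z(v_j)=(1+c_z(u_j))/2$. For $\psi=zh^{1/2}$ and $\xi,\xi'\in W^{\otimes j}$, we have
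$$\inpr{\kappa_\psi(v_j)\xi}{\xi'}=c_z(v_j)\inpr{\xi}{\xi'}.$$
The case $z=1$ shows that $(v_j)$ is null. Hence $g(v_j)\to g(1)$, that is,
$$\int_Y\prod_{i=1}^p\frac{1+z_i(y)^{-a^{(j)}}}{2}\,d\nu(y)\longrightarrow\nu(Y).$$
Each factor has modulus at most $1$, and so $z_i^{a^{(j)}}\to1$ in measure for each $i$.

Consequently, the positive definite function $F(a)=\int z_i(y)^a\,d\nu(y)$ on $L$ satisfies $F(a^{(j)})\to F(0)$ whenever $\ell(a^{(j)})\to0$. From the inequality
$$|F(a)-F(b)|^2\leq2F(0)\Re(F(0)-F(a-b)),$$
we see that $F$ is the composition of $\ell$ with a continuous positive definite function on the closure of $\ell(L)$. By Bochner's theorem, $F(a)=\int_\Theta e^{it\ell(a)}\,d\eta(t)$ for some measure $\eta$. A measure on the dual of $L$ is determined by its Fourier transform. Hence for almost every $y$ there is a unique $t_i(y)\in\Theta$, depending on $y$ in a Borel way, such that $z_i(y)^a=\prod_sh_s^{it_i(y)a_s}$ for all $a\in L$. This means that $z_i(y)$ is a scalar multiple of $h^{it_i(y)}$ on $S$.
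\end{proof}

\section{Classification and property (T)}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
We first claim that, for any finite measure $\nu$ on $\widehat Q\times\cY$, the representation $\int^\oplus\chi\pi_\Lambda\,d\nu$ of $G$ generates all the decomposable operators. Theorem \ref{SW}, applied to the marginal of $\nu$ on $\cY$, shows that its restriction to $G_0$ generates the decomposable operators that depend only on $\Lambda$. These include $\int^\oplus\pi_\Lambda(\alpha)\,d\nu$ for $\alpha\in G$. So the generated algebra also contains multiplication by $\chi(\alpha)$. Together with the functions of $\Lambda$, these functions generate $L^\infty(\nu)$, and the claim follows.

For measures with one or two atoms, the claim gives irreducibility and inequivalence in (1). Applied to the sum of two measures, it shows that any intertwiner between two direct integrals as in (2) is decomposable, which gives uniqueness in (2). It also shows that such a direct integral generates a type I algebra with center $L^\infty(\nu)$. Every representation of a Polish group is a direct sum of separable ones. Therefore the rest of (1), and (3), will follow from existence in (2).

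Let $\rho$ be a separable representation of $G_0$. By Lemma \ref{tame}, it is a countable direct sum of cyclic representations whose positive definite functions, restricted to $\Gamma$, are as in Section 5. By Lemmas \ref{deFinetti} and \ref{phase} and by (\ref{identification}), each of these functions is a countable sum of diagonal matrix coefficients of representations
\begin{equation}\label{model}
\int_Y^\oplus\pi_{t_1(y)}\otimes\dots\otimes\pi_{t_p(y)}\,d\nu(y).
\end{equation}
Since $\Ad\Gamma$ is dense in $G_0$, the representation $\rho$ embeds in a countable direct sum of representations (\ref{model}). Sort the $t_i(y)$, and decompose the tensor powers of each $\pi_t$ into Schur functors. Then (\ref{model}) becomes a finite direct sum of integrals of the form $\int^\oplus\pi_{\Lambda(y)}\,d\nu(y)$. Pushing the measures forward to $\cY$ and dominating all of them by one finite measure $\nu_1$, we embed $\rho$ in the countable multiple of $\int^\oplus\pi_\Lambda\,d\nu_1(\Lambda)$. By Theorem \ref{SW}, the commutant of this multiple is $L^\infty(\nu_1)\overline\otimes B(\ell^2)$. Hence
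\begin{equation}\label{restriction}
\rho\cong\int^\oplus\pi_\Lambda\otimes1_{K_\Lambda}\,d\nu_1(\Lambda)
\end{equation}
for a Borel field of Hilbert spaces $K_\Lambda$. This proves (2) for $G=G_0$.

For $G=\Aut(M)$ we use the usual Mackey argument. Let $\rho$ be a separable representation of $G$, and write its restriction to $G_0$ as in (\ref{restriction}). The right-hand side defines a representation $\tilde\rho$ of all of $G$, and $\tilde\rho(G)\subset\rho(G_0)''$ by Theorem \ref{SW}. Since $G_0$ is normal, $\gamma(\alpha)=\tilde\rho(\alpha)^{-1}\rho(\alpha)$ commutes with $\rho(G_0)$, and hence with $\tilde\rho(G)$. It follows that $\gamma$ is a representation of $G$ that is trivial on $G_0$. We may regard it as a representation of the locally compact abelian group $Q$ on $\int^\oplus K_\Lambda\,d\nu_1$ commuting with $L^\infty(\nu_1)$. The joint spectral decomposition of $\gamma$ and $L^\infty(\nu_1)$ over $\widehat Q\times\cY$ puts $\rho=\tilde\rho\gamma$ in the required form.

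For $M=\cR$, the group $Q$ is trivial and $\cY$ is the countable set of Young diagrams, so we obtain Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Kazhdan}]
Let $\mathbb F$ be the free group on $a,b$. We construct a homomorphism $\beta:\mathbb F\to G_0$ such that each $\pi_t\circ\beta$ is a multiple of the regular representation.

If $M=\cR$, write it as $\bigotimes_{\mathbb F}M_2(\C)$, and let $\beta$ be the Bernoulli shift. The non-trivial tensor products of Pauli matrices form an orthonormal basis of $\cH$. The group $\mathbb F$ permutes them freely, because it is torsion-free.

Otherwise, $M$ contains a unital normal copy of $B(\ell^2(\mathbb F))$. Let $u_g$ be the translations and $p_x$ the minimal diagonal projections in this copy, and put $\beta_g=\Ad u_g$. Then $\pi_t(\beta_g)$ conjugates $Jp_xJ$ to $Jp_{gx}J$, which proves the assertion.

Thus $\pi_\Lambda\circ\beta$ is contained in a multiple of the regular representation whenever $|\Lambda|\geq1$. Let $\rho$ be a representation of $G_0$ without non-zero invariant vectors. Theorem \ref{main2} and Kesten's theorem \cite{Ke} give
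$$\|\rho(\beta_a)+\rho(\beta_a)^*+\rho(\beta_b)+\rho(\beta_b)^*\|\leq2\sqrt3.$$
Hence $\|\rho(\beta_a)\xi-\xi\|^2+\|\rho(\beta_b)\xi-\xi\|^2\geq4-2\sqrt3$ for every unit vector $\xi$.
\end{proof}

\section{Type III$_0$ factors}

\begin{proof}[Proof of Theorem \ref{main3}]
If $M$ is of type I, then $\cInn(M)$ is a quotient of $U(d)$ or of $U(\ell^2)$, and it is of type I by \cite{K}, \cite{O}. In view of Theorem \ref{main2}, it remains to find a non-type I representation when $M$ is of type III$_0$.

Define $\pi_t$ by (\ref{pit}), and let $\Pi=\int^\oplus_\R\pi_t\,dt$, acting on $L^2(M)\otimes L^2(\R)$. Then $\Pi(\Ad u)=\iota(u)(JuJ\otimes1)$, where $\iota(x)$ is the field $t\mapsto\sigma^\varphi_{-t}(x)$. By \cite{C76}, \cite{EW}, the factor $M$ is generated by an increasing sequence of unital full matrix subalgebras. A non-zero vector that is central for their union would give a normal tracial state on $M$, which is impossible. Thus Lemma \ref{compression} gives $\Pi(\cInn(M))''=\iota(M)\vee(M'\otimes1)$, and
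$$\Pi(\cInn(M))'=\iota(M)'\cap\big(M\overline\otimes B(L^2(\R))\big).$$

Let $\widetilde M=M\rtimes_{\sigma^\varphi}\R$ be the core, with dual action $\theta$ and center $Z$. Takesaki duality identifies the inclusion $\iota(M)\subset M\overline\otimes B(L^2(\R))$ with $M\subset\widetilde M\rtimes_\theta\R$. The latter crossed product is the fixed point algebra of $\widetilde M\overline\otimes B(L^2(\R))$ under the tensor product of $\theta$ with conjugation by translations. In this picture $M=\widetilde M^\theta$ is $M\otimes1$ (see \cite[Chapter X]{T}). The Connes--Takesaki relative commutant theorem \cite{CT} says that $M'\cap\widetilde M=Z$. Therefore $\Pi(\cInn(M))'$ is isomorphic to the fixed point algebra of $Z\overline\otimes B(L^2(\R))$, which is $Z\rtimes_\theta\R$.

In type III$_0$, the flow of weights $(Z,\theta)$ is ergodic and not transitive, and hence essentially free. Its crossed product is then a factor that is not of type I (see \cite[Chapter XIII]{T}). So $\Pi|_{\cInn(M)}$ is a factor representation that is not of type I.
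\end{proof}

\end{document}
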